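\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem*{thmA}{Theorem A}
\newtheorem*{thmB}{Theorem B}
\newtheorem*{thmC}{Theorem C}
\theoremstyle{definition}
\newtheorem{remark}{Remark}

\newcommand{\N}{\mathbb N}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\e}{\varepsilon}
\newcommand{\n}{\mathbf n}
\newcommand{\F}{\mathcal F}
\DeclareMathOperator{\ind}{ind}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator*{\osc}{osc}

\begin{document}

\title[The degree of the mean field equation with two parameters]
{The complete degree formula for the mean field equation with two parameters}
\author{Claude}
\date{Autonomous unpublished manuscript}

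\begin{abstract}
Let $M$ be a closed surface of unit area. We study the equation
$$
-\Delta u=\rho_1\left(\frac{h_1e^{u}}{\int_Mh_1e^{u}}-1\right)
-\rho_2\left(\frac{h_2e^{-u}}{\int_Mh_2e^{-u}}-1\right),
$$
whose Leray--Schauder degree was found by Jevnikar, Wei and Yang when one
parameter is less than $16\pi$. We determine the degree for all
$\rho_1,\rho_2\notin8\pi\N$. Its generating function is
$\Theta(x,y)^{\chi(M)}/((1-x)(1-y))$, where $\Theta$ is Jacobi's triple product.

The proof localizes the degree at the critical points of a Morse function and
reduces it to an ordinary differential equation. It also covers singular
sources of integer strength and the Tzitz\'eica equation. As an application we
obtain solutions on the sphere in infinitely many new ranges of the parameters.
\end{abstract}

\maketitle

\section{Introduction}

The subject of this paper is the sinh-Gordon mean field equation
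\begin{equation}\label{eq}
-\Delta u=\rho_1\left(\frac{h_1e^{u}}{\int_Mh_1e^{u}}-1\right)
-\rho_2\left(\frac{h_2e^{-u}}{\int_Mh_2e^{-u}}-1\right)\quad\text{on }M.
\end{equation}
Here $M$ is a closed, connected, orientable Riemannian surface of area one,
the weights $h_1,h_2$ are smooth and positive, and $\rho_1,\rho_2>0$.
Solutions are sought in $\mathring H^1=\{u\in H^1(M):\int_Mu=0\}$. We write
$\chi=\chi(M)$ for the Euler characteristic, $\N=\{1,2,\dots\}$ and
$\N_0=\N\cup\{0\}$. The equation goes back to the statistical mechanics of
point vortices of both signs \cite{jm,pl}. Our purpose is to find its
Leray--Schauder degree for all non-critical values of the parameters.

\medskip

For $\rho_2=0$ the answer is classical. Building on \cite{bm,ls}, Li \cite{li}
showed that the degree is defined for $\rho_1\notin8\pi\N$. Chen and Lin
computed it by constructing the bubbling solutions at each critical value and
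adding up their contributions.

\begin{thmA}[\cite{cl1}]
If $\rho_2=0$ and $\rho_1\in(8k\pi,8(k+1)\pi)$, the degree of \eqref{eq} is
$b_k$, where $\sum_{k\ge0}b_kx^k=(1-x)^{\chi-1}$.
\end{thmA}

\noindent The version with singular sources is in \cite{cl2}.

With two parameters, blow up is much more varied. By \cite{jwyz,jwy2}, see also
\cite{os}, the pair of local masses at a blow up point has the form
\begin{equation}\label{masses}
8\pi\left(\frac{m(m+1)}2,\frac{m(m-1)}2\right),\qquad m\in\Z\setminus\{0\}.
\end{equation}
Bubbles can form towers of any height \cite{gp} or clusters \cite{ew}, and one
of the two exponentials can keep a residual mass \cite{ajy}. Nevertheless the
solutions are bounded when $\rho_1,\rho_2\notin8\pi\N$, see \cite{jwy}. The
degree therefore has a constant value $d_{k,l}$ for
\begin{equation}\label{block}
\rho_1\in(8k\pi,8(k+1)\pi),\qquad\rho_2\in(8l\pi,8(l+1)\pi),\qquad k,l\in\N_0 .
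\end{equation}
Jevnikar \cite{j2} proved that $d_{k,k}$ is odd. Jevnikar, Wei and Yang
computed the jump at $\rho_1=8\pi$ through a shadow system, with the following
outcome.

\begin{thmB}[\cite{jwy}]
For all $l\ge0$ one has $d_{0,l}=b_l$ and
$d_{1,l}=b_l-\chi\,(b_l+b_{l-1}+b_{l-2})$, where $b_{-1}=b_{-2}=0$.
\end{thmB}

To our knowledge no formula has been available for $k,l\ge2$. The closest
recent progress concerns the $SU(3)$ Toda system, whose degree has been
computed by Lee, Li, Wei, Yang and Zhang \cite{llwyz1,llwyz2}; see \cite{hwz}
for surfaces with boundary. The proof in \cite{llwyz1} again evaluates the
jumps, which involve two types of blow up points. For \eqref{eq} the same
strategy would have to deal with infinitely many of the types \eqref{masses}.

\medskip

We take a different route and obtain all the numbers $d_{k,l}$ at once.
Consider the formal power series
\begin{equation}\label{theta}
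\begin{split}
\Theta(x,y)&=\sum_{m\in\Z}(-1)^mx^{m(m+1)/2}y^{m(m-1)/2}\\
&=\prod_{n\ge1}(1-x^ny^n)(1-x^ny^{n-1})(1-x^{n-1}y^n),
\end{split}
\end{equation}
where the second equality is Jacobi's triple product identity.

\begin{theorem}\label{main}
For all smooth positive $h_1,h_2$, the degrees of \eqref{eq} are given by
$$
\sum_{k,l\ge0}d_{k,l}\,x^ky^l=\frac{\Theta(x,y)^{\chi(M)}}{(1-x)(1-y)} .
$$
\end{theorem}

\begin{remark}
Since $\Theta=(1-y)\big(1-x(1+y+y^2)\big)+O(x^2)$, the coefficients of $x^0$
and $x^1$ give back Theorems A and B. Neither is used in the proof. On a torus
we get $d_{k,l}=1$ for all $k,l$.
\end{remark}

If $\chi\le0$, equation \eqref{eq} is solvable for all non-critical parameters
by the variational argument of \cite{bjmr}. On the sphere, with both parameters
above $8\pi$, solutions for arbitrary weights were known for $k=l$
\cite{j1,j2} and for $\{k,l\}=\{1,3\}$ \cite{jwy}. Theorem \ref{main} gives
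squares of parameters of arbitrarily large size.

\begin{corollary}\label{sphere}
Let $M$ be a sphere.
\begin{itemize}
\item[(i)] The degree $d_{k,l}$ is odd if and only if there is $j\in\N_0$ such
that both $k$ and $l$ lie in $[j(j+1),(j+1)(j+2))$. Hence \eqref{eq} has a
solution whenever
$$
\rho_1,\rho_2\in\big(8\pi j(j+1),\,8\pi(j+1)(j+2)\big)\setminus8\pi\N
\quad\text{for some }j\in\N_0 .
$$
\item[(ii)] $d_{k,k}=(-1)^{1+\lfloor\sqrt{4k+1}\rfloor}$.
\item[(iii)] $d_{k,l}=0$ if $|\sqrt{4k+1}-\sqrt{4l+1}|\ge2$.
\end{itemize}
\end{corollary}

\noindent The first values on the sphere are listed below. Where the degree
vanishes we make no claim about solvability.
$$
\begin{array}{c|rrrrrrrrrr}
k\backslash l&0&1&2&3&4&5&6&7&8&9\\ \hline
0&1&-1&0&0&0&0&0&0&0&0\\
1&-1&-1&0&2&0&0&0&0&0&0\\
2&0&0&1&1&-1&-1&0&0&0&0\\
3&0&2&1&1&-1&-1&-2&0&0&0\\
4&0&0&-1&-1&-1&-1&0&2&2&0
\end{array}
$$

\medskip

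Theorem \ref{main} is a special case of a result for the equation
\begin{equation}\label{gen}
-\Delta u=\rho_1\left(\frac{h_1e^{u}}{\int_Mh_1e^{u}}-1\right)
-\frac{\rho_2}{\gamma}\left(\frac{h_2e^{-\gamma u}}{\int_Mh_2e^{-\gamma u}}-1\right),
\qquad\gamma\in\{1,2\}.
\end{equation}
For $\gamma=2$ this is the Tzitz\'eica equation studied in \cite{jy}. We now
allow the weights to carry singular sources:
\begin{equation}\label{weights}
h_i=h_i^*\exp\Big(-4\pi\sum_{q\in S}\alpha_{q,i}\,G(\cdot,q)\Big),\qquad
\alpha_q=(\alpha_{q,1},\alpha_{q,2})\in\N_0^2 .
\end{equation}
Here $S\subset M$ is finite, $h_i^*$ is smooth and positive, and $G$ is the
Green function of $-\Delta$ with zero mean. We put $\alpha_p=0$ for
$p\notin S$.

Set $\kappa_1=1$ and $\kappa_2=-\gamma$. Given $\alpha\in\N_0^2$, define for
$s\in\R^2$
\begin{equation}\label{beta}
\nu(s)=\frac{s_1}{\kappa_1}+\frac{s_2}{\kappa_2},\qquad
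\beta_i(s)=1+\alpha_i-2\kappa_i\nu(s),\qquad
\mathsf r_i(s)=s+\beta_i(s)\mathbf e_i,
\end{equation}
where $\mathbf e_1,\mathbf e_2$ is the standard basis. Starting from $s^0=0$,
apply the two maps $\mathsf r_i$ alternately:
$$
s^1=\mathsf r_1(0),\ \ s^2=\mathsf r_2(s^1),\ \dots\qquad\text{and}\qquad
s^{-1}=\mathsf r_2(0),\ \ s^{-2}=\mathsf r_1(s^{-1}),\ \dots
$$
We have $\beta_i\circ\mathsf r_i=-\beta_i$, the function
$\gamma\beta_1+\beta_2$ is a positive constant, and $2\kappa_i/\kappa_j\in\Z$.
So each step $\mathsf r_i$ adds a positive integer to the $i$-th coordinate and
leads to a point where $\beta_i<0$. Therefore
$$
\Theta_\alpha(x,y)=\sum_{m\in\Z}(-1)^mx^{s^m_1}y^{s^m_2}
$$
is a power series with constant term $1$.

\begin{theorem}\label{main2}
Let $\gamma\in\{1,2\}$ and let $h_1,h_2$ be as in \eqref{weights}. In each
range \eqref{block} the degree $d_{k,l}$ of \eqref{gen} is well defined, and
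$$
\sum_{k,l\ge0}d_{k,l}\,x^ky^l
=\frac{\Theta_0(x,y)^{\chi(M)-|S|}}{(1-x)(1-y)}\prod_{q\in S}\Theta_{\alpha_q}(x,y).
$$
\end{theorem}

The series $\Theta_\alpha$ is the numerator in the Weyl--Kac character formula
for the affine algebra $A_1^{(1)}$ if $\gamma=1$, and $A_2^{(2)}$ if
$\gamma=2$. Thus Theorem \ref{main2} is an affine counterpart of the formulas
in \cite{llwyz1,llwyz2}. The link between local masses and affine Weyl groups
was already observed in \cite{cwyz}. The character formula has the following
consequence; for $S=\emptyset$ the existence statement is due to
\cite{bjmr,jy}.

\begin{corollary}\label{genus}
In the setting of Theorem \ref{main2}, suppose $\chi(M)\le0$. Then
$d_{k,l}\ge1$ for all $k,l$, and \eqref{gen} is solvable for all
$\rho_1,\rho_2\notin8\pi\N$.
\end{corollary}

Let us describe the proof, which needs no sharp estimate of bubbling solutions.
We deform the nonlocal factors $\rho_i/\int_Mh_ie^{\kappa_iu}$ into a small
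constant $\e$. The degree then counts the solutions of the new equation whose
masses are below $\rho_1$ and $\rho_2$. We also multiply the weights by
$e^{tF}$, where $F$ is a Morse function and $t$ is large, in the spirit of
Witten's deformation \cite{w}. This confines the mass near the critical points
of $F$, and the generating function splits into one factor for each of them. At
a maximum or a minimum the local problem is rotation invariant, so only radial
solutions count, and a shooting argument gives $\Theta_\alpha$. (Rotation
invariance was used by Lin \cite{lin} to compute degrees for the one-parameter
equation on the sphere.) The factor of a saddle is then forced to be
$\Theta_0^{-1}$, because the degree does not depend on $F$.

\medskip

Section \ref{sec:conc} contains the blow up analysis and the a priori bound.
The factorization of the degree is established in Section \ref{sec:loc}, and
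the radial factors are computed in Section \ref{sec:rad}. The results stated
above are proved in Section \ref{sec:proof}.

\section{The concentration phenomenon and the a priori bound}\label{sec:conc}

In this section we show that local masses are integer multiples of $8\pi$.
Results of this kind are known, see \cite{jwyz,jwy2,jy,cwyz}. We give a proof
because we need a form that applies to all our deformations. It relies on the
following fact.

\begin{thmC}[{\cite[Theorem 2.1]{lwyz}; \cite{chli} if there are no sources}]
Let $\Delta w+e^w=4\pi\sum_pn_p\delta_p$ in $\R^2$, where the sum is finite and
$n_p\in\N$. If $\int_{\R^2}e^w<\infty$, then $\int_{\R^2}e^w\in8\pi\N$.
\end{thmC}

Let $N(z)=-\frac1{2\pi}\log|z|$. For a pair $f=(f_1,f_2)$ of numbers, functions
or measures we write $|f|=|f_1|+|f_2|$ and define $\nu(f)$ as in \eqref{beta}.
Note that $|\kappa_i\nu(f)|\le2|f|$.

Let $B\subset\R^2$ be an open disc centered at $0$, and let $\alpha\in\N_0^2$.
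A sequence of pairs $f_n$ of continuous functions on $B$ is called
\emph{$\alpha$-admissible} if $\sup_n\int_B|f_n|<\infty$ and
\begin{equation}\label{adm}
f_{i,n}=c_{i,n}|z|^{2\alpha_i}e^{\kappa_iv_n+g_{i,n}},\qquad
v_n=N*\big(\nu(f_n)1_B\big),
\end{equation}
where the $c_{i,n}$ are positive constants, $g_{i,n}\in C^1(B)$,
$g_{i,n}(0)=0$, and $\nabla g_{i,n}$ is locally bounded in $B$, uniformly in
$n$.

The potential of a bounded mass lying outside a disc has locally bounded
gradient inside it. Hence admissibility is preserved by restriction to a
concentric disc. The restriction to a disc not containing $0$, or to any disc
if $\alpha=0$, is $0$-admissible after a translation. Likewise
$r_n^2f_n(z_n+r_n\,\cdot)$ is $\alpha$-admissible in $B_R$ if the discs
$B_{Rr_n}(z_n)$ stay in a compact subset of $B$, with $z_n=0$ in case
$\alpha\ne0$.

For a vector field $X\in C_c^\infty(B,\R^2)$, expand the identity
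$\sum_i\kappa_i^{-2}\int\dv(f_{i,n}X)=0$ and symmetrize the term containing
$\nabla v_n$, as in \cite{os}. Dropping the index $n$, we get
\begin{equation}\label{virial}
\begin{split}
&\sum_i\frac1{\kappa_i^2}\int_B\Big(\dv X+2\alpha_i\frac{X\cdot z}{|z|^2}
+X\cdot\nabla g_i\Big)f_i\\
&\qquad=\frac1{4\pi}\int_B\int_B\frac{(X(z)-X(\xi))\cdot(z-\xi)}{|z-\xi|^2}\,
\nu(f)(z)\,\nu(f)(\xi)\,dz\,d\xi .
\end{split}
\end{equation}

In the next three statements $f_n$ is $\alpha$-admissible and converges to a
pair of measures $\mu=(\mu_1,\mu_2)$ when tested against $C_c(B)$. We write
$$
\mu(\{0\})=8\pi s .
$$
The first statement is the small mass estimate of Brezis and Merle \cite{bm}.

\begin{lemma}\label{small}
Every atom $p$ of $\mu$ satisfies $|\mu|(\{p\})\ge2$, so the set $Z$ of atoms
is finite. Along a subsequence, $c_{i,n}\to c_i\in[0,\infty)$,
$g_{i,n}\to g_i$ locally uniformly, and $v_n\to v$ in $L^1(B)$ and in
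$C^1_{loc}(B\setminus Z)$. In particular
$$
\mu_i=c_i|z|^{2\alpha_i}e^{\kappa_iv+g_i}\,dz+\sum_{p\in Z}\mu_i(\{p\})\delta_p,
\qquad-\Delta v=\nu(\mu)\ \text{ in }B.
$$
\end{lemma}

\begin{proof}
The sequence $v_n$ is bounded in $W^{1,1}(B)$. Jensen's inequality on a smaller
disc and the mass bound then give $c_{i,n}\le C$.

Suppose $|\mu|(\{p\})<2$. Choose a small disc $B'$ centered at $p$ with
$\int_{B'}|f_n|\le2$ for large $n$. For $z$ near $p$,
$$
3|\kappa_iv_n(z)|\le C+\frac3\pi\int_{B'}\log\frac1{|z-\xi|}\,|f_n|(\xi)\,d\xi,
$$
and so, by Jensen's inequality,
\begin{equation}\label{jensen}
e^{3|\kappa_iv_n(z)|}\le C\int_{B'}|z-\xi|^{-6/\pi}\,
\frac{|f_n|(\xi)\,d\xi}{\int_{B'}|f_n|}.
\end{equation}
As $6/\pi<2$, the functions $f_n$ are bounded in $L^3$ near $p$. Hence $p$ is
not an atom, and $v_n$ is bounded in $W^{2,3}$ near $p$. All assertions follow.
\end{proof}

\begin{lemma}\label{poho}
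If $s\ne0$, then one of the numbers $\beta_1(s),\beta_2(s)$ is at most $-1$ and
the other is at least $1$. If $\mu$ has an atom anywhere in $B$, then $c_1=0$
or $c_2=0$.
\end{lemma}

\begin{proof}
Use \eqref{virial} with $X=\zeta(z/\delta)z$, where $\zeta\in C_c^\infty(B_2)$
equals $1$ on $B_1$. The kernel on the right is bounded independently of
$\delta$. It equals $1$ on $B_\delta\times B_\delta$ and is $O(\sqrt\delta)$
outside $B_{\sqrt\delta}\times B_{\sqrt\delta}$. Letting $n\to\infty$ and then
$\delta\to0$, we obtain
$$
\nu(s)^2=\sum_i\kappa_i^{-2}(1+\alpha_i)s_i .
$$
Let $s\neq0$. Then $\nu(s)\ne0$, and we denote by $i$ the index with
$\kappa_i\nu(s)>0$. Since $s_i\ge\kappa_i\nu(s)$, the identity gives
$\kappa_i\nu(s)\ge1+\alpha_i$, so $\beta_i(s)\le-1$. For the other index $i'$
we have $\kappa_{i'}\nu(s)<0$, so $\beta_{i'}(s)\ge1$.

The mean $\bar v(r)$ of $v$ over $\partial B_r$ satisfies
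$-r\bar v'(r)=\frac1{2\pi}\nu(\mu(B_r))\to4\nu(s)$ as $r\to0$. By Jensen's
inequality, the mean of $|z|^{2\alpha_i}e^{\kappa_iv}$ over $\partial B_r$ is at
least $r^{2\beta_i(s)-2+o(1)}$. This function is therefore not integrable near
$0$, and $c_i=0$.

If the atom is at $p\ne0$, the same argument in a small disc about $p$ shows
that the density of some $\mu_i$ vanishes near $p$. Again $c_i=0$.
\end{proof}

\begin{proposition}\label{quant}
We have $s\in\N_0^2$.
\end{proposition}

\begin{proof}
We treat first $\alpha=0$ and then $\alpha\ne0$. In both cases we argue by
induction on the integer part of $\sigma=8\pi|s|$, over all admissible
sequences. If $\sigma<2$, then $s=0$ by Lemma \ref{small}.

Let $\sigma\ge2$. Fix a small $\delta>0$ with $\overline B_{8\delta}\subset B$
and $|\mu|(\overline B_{8\delta}\setminus\{0\})<\frac12$. For large $n$ choose a
disc with
$$
\int_{B_{r_n}(z_n)}|f_n|=\sigma-1 .
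$$
If $\alpha\ne0$ we take $z_n=0$. If $\alpha=0$ we take a disc of least radius
among all such discs with center in $\overline B_\delta$. In both cases
$r_n\to0$ and $z_n\to0$. The sequence $\tilde f_n=r_n^2f_n(z_n+r_n\,\cdot)$ is
$\alpha$-admissible in every $B_R$. Along a subsequence it converges to a pair
$\tilde\mu$ of finite measures on $\R^2$, and the conclusions of
Lemma \ref{small} hold in each $B_R$, $R\in\N$.

\smallskip
\noindent\emph{Step 1: $\tilde\mu(\R^2)=8\pi s$.}
For large $n$ the annulus $\{r_n<|z-z_n|<4\delta\}$ carries mass less than
$\frac32$. It follows that, for large $n$,
\begin{equation}\label{osc}
\osc_{r\le|z-z_n|\le2r}\log f_{i,n}\le C\qquad\text{whenever }2r_n\le r\le\delta .
\end{equation}
Indeed, take any sequence of such radii and rescale by them. We get an
admissible sequence in $B_4$ with mass less than $\frac32$ in
$B_4\setminus\overline B_{1/2}$. By Lemma \ref{small}, along a subsequence the
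gradients of the logarithms are bounded on $\overline B_2\setminus B_1$.

Let $w_{i,n}(\tau)$ be $2\tau$ plus the mean of $\log f_{i,n}$ over
$\partial B_{e^\tau}(z_n)$. By \eqref{adm},
$$
w_{i,n}'(\tau)=2\beta_i\Big(\frac1{8\pi}\int_{B_{e^\tau}(z_n)}f_n\Big)+O(e^\tau).
$$
For $r_n\le e^\tau\le\delta$ and large $n$ we have
$|\int_{B_{e^\tau}(z_n)}f_n-8\pi s|\le2$. Hence
$|w'_{i,n}-2\beta_i(s)|\le\frac2\pi+O(\delta)\le1$ if $\delta$ was chosen small.
By Lemma \ref{poho}, $w'_{i,n}$ has constant sign and $|w'_{i,n}|\ge1$ in this
range. Using \eqref{osc} twice, we find for $R\ge2$ and $\delta'\le\delta$
\begin{align*}
\int_{Rr_n<|z-z_n|<\delta'}f_{i,n}
&\le C\int_{\log(Rr_n)}^{\log\delta'}e^{w_{i,n}}\,d\tau
\le C\big(e^{w_{i,n}(\log(Rr_n))}+e^{w_{i,n}(\log\delta')}\big)\\
&\le C\int_{B_{2R}\setminus B_R}\tilde f_{i,n}
+C\int_{\delta'<|z-z_n|<2\delta'}f_{i,n}.
\end{align*}
Let $n\to\infty$, and then $R\to\infty$ and $\delta'\to0$. The right-hand side
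tends to zero because $\tilde\mu$ and $\mu$ are finite. This proves Step 1.

\smallskip
\noindent\emph{Step 2: the atoms of $\tilde\mu$ have masses in $8\pi\N_0^2$.}
If $\alpha=0$, the minimality of $r_n$ shows that each atom has total mass at
most $\sigma-1$, so the induction hypothesis applies. If $\alpha\ne0$, then
$|\tilde\mu|(\{0\})\le\sigma-1$ and the induction hypothesis applies at the
origin. The other atoms are covered by the case $\alpha=0$.

\smallskip
\noindent\emph{Step 3: the density $\tilde f$ of $\tilde\mu$ has integral in
$8\pi\N_0^2$.}
By \eqref{adm}, the product $f_{1,n}^\gamma f_{2,n}$ is uniformly bounded near
$0$. Thus $\tilde f_{1,n}^\gamma\tilde f_{2,n}\to0$ locally uniformly. By
Lemma \ref{small}, each $\tilde f_i$ is either zero or positive off a finite
set, so at most one of them is nonzero.

Suppose $\tilde f_i=e^w$ is nonzero. Then $\log\tilde f_{i,n}\to w$ in
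$L^1_{loc}$, while the gradient of $g_{i,n}(z_n+r_n\,\cdot)$ tends to zero
locally uniformly. Hence $\Delta w=4\pi\alpha_i\delta_0-\kappa_i\nu(\tilde\mu)$.
By Step 2 and the fact that $2\kappa_i/\kappa_j\in\Z$, this reads
$$
\Delta w+e^w=4\pi\sum_pn_p\delta_p,\qquad n_p\in\Z,
$$
with a finite sum. Near $p$ the function $w-2n_p\log|z-p|$ is superharmonic,
hence bounded below. As $e^w$ is integrable, $n_p\ge0$. Theorem C now gives
$\int e^w\in8\pi\N$.

The three steps together show that $s\in\N_0^2$.
\end{proof}

We deduce an a priori bound for a family of equations depending on an extra
parameter $\lambda\ge0$:
\begin{equation}\label{lambda}
u=\int_MG(\cdot,\xi)\,\nu(f)(\xi),\qquad f_i=\e_ih_ie^{\kappa_iu},\qquad
\frac1{\e_i}=\lambda+\frac1{\rho_i}\int_Mh_ie^{\kappa_iu}.
\end{equation}
For $\lambda=0$ this is \eqref{gen} with the normalization $\int_Mu=0$.

\begin{proposition}\label{bound}
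Let $\rho_1,\rho_2$ vary in a compact subset of $(0,\infty)\setminus8\pi\N$, let
$\log h_i^*$ be bounded in $C^1(M)$, and let $\lambda\ge0$ be bounded. Then the
solutions of \eqref{lambda} are uniformly bounded.
\end{proposition}

\begin{proof}
Take a sequence of solutions $u_n$ with $\|u_n\|_\infty\to\infty$. We have
\begin{equation}\label{massid}
\int_Mf_{i,n}=\rho_{i,n}(1-\lambda_n\e_{i,n}),
\end{equation}
so we may assume that $f_n\rightharpoonup\mu$ and $\rho_{i,n}\to\rho_i$. In a
small isothermal disc centered at any point $p$, the densities of $f_n$ with
respect to $dz$ are $\alpha_p$-admissible. Moreover $\log(c_{i,n}/\e_{i,n})$ is
bounded and $u_n-v_n$ is locally bounded.

By Lemma \ref{small}, $\mu$ must have an atom. By Lemma \ref{poho},
$\e_{i,n}\to0$ for some $i$, along a subsequence. Then $\mu_i$ is purely atomic,
and $\mu_i(M)\in8\pi\N_0$ by Proposition \ref{quant}. But \eqref{massid} gives
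$\mu_i(M)=\rho_i$, a contradiction.
\end{proof}

\section{Localization of the degree}\label{sec:loc}

The goal of this section is to write the generating function as a product over
the critical points of a Morse function.

Let $T$ be a completely continuous map of a Banach space. A set $\F$ of fixed
points is called \emph{isolated} if it is compact and relatively open in the set
of all fixed points. Its index $\ind(T,\F)$ is the degree of $I-T$ on a small
neighborhood of $\F$. We use the standard properties of the index, see
\cite{gd}. It is additive, and it is multiplicative for product maps. It is
commutative: $\ind(AB,\F)=\ind(BA,B\F)$ for continuous maps $A,B$ with $A$
completely continuous and $B$ bounded on bounded sets. It is homotopy invariant:
if a compact set is relatively open in $\{(\theta,u):T_\theta u=u\}$, all its
slices have the same index.

The fixed point map of \eqref{gen} is the composition of
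$u\mapsto\nu(f)\in L^2(M)$ with the Green operator, both on $\mathring H^1$ and
on $C(M)$. By commutativity we may compute the degree in $C(M)$. By
Proposition \ref{bound}, $d_{k,l}$ is well defined and does not depend on
$h_1^*,h_2^*$ or on the point chosen in \eqref{block}.

\medskip

We call a Morse function $F$ on $M$ \emph{adapted} if its critical set $P$
contains $S$ and the following holds. There are disjoint closed discs $D_p$,
$p\in P$, each identified with $\overline B_1$ by an isothermal chart centered
at $p$ and defined in a neighborhood of $D_p$, such that
$$
F=F(p)+Q_p\ \text{ on }D_p,\qquad Q_p\in\{|z|^2,\ z_1^2-z_2^2,\ -|z|^2\},
$$
and $Q_q=-|z|^2$ for $q\in S$.

Any Morse function with at least $|S|$ local maxima can be made adapted, without
changing the number of critical points of each index. Indeed, after
multiplication by a large constant it has disjoint, positively oriented Morse
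charts of radius one. By the disc theorem \cite[Chapter 8]{h}, a diffeomorphism
of $M$ carries them to any given family of as many disjoint, positively oriented
isothermal discs.

Fix an adapted $F$. Let $D=\bigcup_pD_p$, and let $D(r)$ be the union of the
subdiscs $\{|z|<r\}$. On $D_p$ the measure $h_i\,dv_M$ equals
$|z|^{2\alpha_{p,i}}e^{\omega_i}dz$ with $\omega_i$ smooth. On $D\times D$ we
write $G=N_0+\mathcal R$, where $N_0(z,\xi)=N(z-\xi)$ if $z,\xi$ lie in the same
disc and $N_0=0$ otherwise. The function $\mathcal R$ is smooth.

For $t>0$, $\theta\in[0,1]$ and constants $\e_1,\e_2\in(0,1]$ we consider the
completely continuous maps
\begin{equation}\label{T}
Tu=\int_\Omega K(\cdot,\xi)\,\nu(f)(\xi),\qquad f_i=\e_iV_ie^{\kappa_iu},\qquad
u\in C(\Omega),
\end{equation}
in the following three cases.
\begin{itemize}
\item[(I)] $\Omega=M$ with its area element, $K=G$, and
$V_i=h_ie^{tF}(1_D+\theta1_{M\setminus D})$.
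\item[(II)] $\Omega=D$ with the measure $dz$, $K=N_0+\theta\mathcal R$, and
$V_i=|z|^{2\alpha_{p,i}}e^{tQ_p+\theta(\omega_i+tF(p))}$ on $D_p$.
\item[(III)] $\Omega$ is a single disc $D_p$ with the measure $dz$, $K=N_0$, and
$V_i=|z|^{2\alpha_{p,i}}e^{tQ_p}$.
\end{itemize}
In each case we put $\Omega^*=\Omega\setminus D(\frac12)$.

\begin{lemma}\label{confine}
Given $\Lambda>0$ there is $t_0$ with the following property. Fix $t\ge t_0$,
and consider all fixed points of the maps \eqref{T} that satisfy
\begin{equation}\label{cond}
\int_\Omega|f|\le\Lambda,\qquad\int_{\Omega^*}|f|\le1 .
\end{equation}
\begin{itemize}
\item[(i)] In case \textup{(I)} with $\theta=1$, the second inequality in
\eqref{cond} follows from the first.
\item[(ii)] For each $c>0$, the fixed points with $\e_1,\e_2\ge c$ are uniformly
bounded.
\item[(iii)] As $\max\{\e_1,\e_2\}\to0$ we have, uniformly and for each
$D_p\subset\Omega$,
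$$
\int_{\Omega^*}|f|\to0,\qquad\dist\Big(\int_{D_p}f,\ 8\pi\N_0^2\Big)\to0 .
$$
\end{itemize}
\end{lemma}

\begin{proof}
Assume for the moment only that $\int_\Omega|f|\le\Lambda$. Let $B$ be the
interior of a disc $D_p\subset\Omega$. In case (I) with $\theta=1$, we also
allow any isothermal disc whose closure avoids $P$. The densities of $f$ with
respect to $dz$ have the form \eqref{adm} in $B$, with
$$
\nabla g_i=t\nabla F+O(1).
$$
The term $O(1)$ is locally bounded in $B$, independently of $t,\theta,\e_1,\e_2$.
Apply \eqref{virial} with $X=\zeta\nabla F$, where
$0\le\zeta\in C_c^\infty(B\setminus P)$. The kernel on the right is bounded, so
$$
t\int_B\zeta|\nabla F|^2|f|\le C(\zeta,\Lambda).
$$
Using finitely many such functions $\zeta$, we find $t_0$ such that for
$t\ge t_0$ the mass in $D(\frac12)\setminus D(\frac14)$ is at most $\frac12$. In
case (I) with $\theta=1$ we get the same bound for the mass in
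$M\setminus D(\frac14)$. This proves (i).

Now fix $t\ge t_0$ and assume \eqref{cond}. The mass outside $D(\frac14)$ is at
most $\frac32$, and $|K(z,\xi)|\le\frac1{2\pi}\log^+\frac1{\dist(z,\xi)}+C$. As
in \eqref{jensen}, $f$ is bounded in $L^3(\Omega\setminus D(\frac13))$; this
uses only that $\e_iV_i$ is bounded. Hence $u$ is uniformly bounded on
$\Omega^*$.

Along any sequence of such fixed points, the densities are $\alpha_p$-admissible
in the interior of $D_p$, with $\log(c_{i,n}/\e_{i,n})$ bounded and $u_n-v_n$
locally bounded. In the situation of (ii), a limit measure has no atoms by
Lemma \ref{poho}, and Lemma \ref{small} bounds $u_n$ on
$\overline{D(\frac12)}$. In the situation of (iii), $f_n\to0$ uniformly on
$\Omega^*$ and every limit measure is purely atomic by Lemma \ref{small}.
Proposition \ref{quant} completes the proof.
\end{proof}

From now on, \emph{for $t$ large and $\e$ small} means: for every $t\ge t_0$ and
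every $\e\in(0,\e_0(t)]$, with suitable $t_0$ and $\e_0(t)>0$. Finitely many
statements of this kind can be made to hold simultaneously.

The map (III) with $\e_1=\e_2=\e$ does not involve the surface. Apart from $t$
and $\e$, it depends only on $Q=Q_p$ and $\alpha=\alpha_p$, and we call it
$T_{Q,\alpha}$. For $\n\in\N_0^2$ let $\F_{Q,\alpha}(\n)$ be the set of its fixed
points such that
\begin{equation}\label{Fn}
\Big|\int_{B_1}f-8\pi\n\Big|\le1,\qquad\int_{B_1\setminus B_{1/2}}|f|\le1 .
\end{equation}
By Lemma \ref{confine}, for $t$ large and $\e$ small this set is compact and
both inequalities are strict on it. So it is isolated, and we can define
$$
e_{Q,\alpha}(\n)=\ind\big(T_{Q,\alpha},\F_{Q,\alpha}(\n)\big).
$$
We do not need to know in advance that this number is independent of $t$ and
$\e$.

Fix $(k,l)\in\N_0^2$. We write $\equiv$ for congruence of power series modulo
the ideal $(x^{k+1},y^{l+1})$, we order $\N_0^2$ componentwise, and we set
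$$
E_{Q,\alpha}(x,y)=\sum_{\n\le(k,l)}e_{Q,\alpha}(\n)\,x^{n_1}y^{n_2}.
$$

\begin{proposition}\label{factor}
Let $F$ be adapted. For $t$ large and $\e$ small,
$$
(1-x)(1-y)\sum_{k',l'\ge0}d_{k',l'}\,x^{k'}y^{l'}\equiv\prod_{p\in P}E_{Q_p,\alpha_p}(x,y).
$$
\end{proposition}

\begin{proof}
It suffices to prove
\begin{equation}\label{sum}
d_{k,l}=\sum_{\sum_p\n_p\le(k,l)}\ \prod_{p\in P}e_{Q_p,\alpha_p}(\n_p),
\end{equation}
since the same argument applies to the finitely many pairs $(k',l')\le(k,l)$.
Take $\rho_1=8\pi(k+\frac12)$, $\rho_2=8\pi(l+\frac12)$ and
$\Lambda=\rho_1+\rho_2$, and fix $t$ large. We shall follow the fixed points
that satisfy
\begin{equation}\label{star}
\int_\Omega f_i\le\rho_i\quad(i=1,2),\qquad\int_{\Omega^*}|f|\le1 .
\end{equation}
Each $\rho_i$ is at distance $4\pi$ from $8\pi\Z$. By Lemma \ref{confine}(iii),
if $\e$ is small and $\e_1,\e_2\le\e$, every fixed point of \eqref{T} with
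\eqref{star} satisfies
\begin{equation}\label{strict}
\int_\Omega f_i\le\rho_i-1\quad(i=1,2),\qquad\int_{\Omega^*}|f|\le\frac12 .
\end{equation}
Hence in Steps 2--4 the conditions \eqref{star} select a subset of the fixed
points which is both closed and relatively open.

\smallskip
\noindent\emph{Step 1.}
Replace $h_i$ by $V_i=h_ie^{tF}$, which does not change $d_{k,l}$. Then increase
$\lambda$ in \eqref{lambda} from $0$ to $1/\e$. By Proposition \ref{bound}, the
total index of the resulting map is still $d_{k,l}$. All its fixed points satisfy
\eqref{star}, by \eqref{massid} and Lemma \ref{confine}(i).

\smallskip
\noindent\emph{Step 2.}
In the map (I) with $\theta=1$, let the coefficients depend on $u$ through
$$
\frac1{\e_i}=\frac1\e+\frac{\vartheta}{\rho_i}\int_MV_ie^{\kappa_iu},\qquad
\vartheta\in[0,1].
$$
For $\vartheta=1$ this is the map reached in Step 1. A fixed point is also a
fixed point of (I) with constant coefficients, namely
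$$
\e_i=\e\Big(1-\frac\vartheta{\rho_i}\int_Mf_i\Big)\le\e .
$$
If it satisfies \eqref{star}, then \eqref{strict} gives $\e_i\ge\e/\rho_i$. By
Lemma \ref{confine}(ii), these pairs $(\vartheta,u)$ form a compact set. Passing
to $\vartheta=0$, we see that $d_{k,l}$ is the index of the fixed points with
\eqref{star} of the map (I), with $\theta=1$ and $\e_1=\e_2=\e$.

\smallskip
\noindent\emph{Step 3.}
Decrease $\theta$ from $1$ to $0$ in (I). By \eqref{strict} and
Lemma \ref{confine}(ii), the index is unchanged. For $\theta=0$ the map factors
through the restriction $C(M)\to C(D)$. By commutativity we may replace it by
the induced map on $C(D)$, which is (II) with $\theta=1$. The conditions
\eqref{star} are the same for both maps.

\smallskip
\noindent\emph{Step 4.}
Decrease $\theta$ from $1$ to $0$ in (II). For the same reasons the index is
unchanged. For $\theta=0$ we have the product of the maps $T_{Q_p,\alpha_p}$ on
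$C(D)=\prod_pC(D_p)$. By Lemma \ref{confine}(iii), for $\e$ small its fixed
points with \eqref{star} form the disjoint union of the sets
$$
\prod_{p\in P}\F_{Q_p,\alpha_p}(\n_p),\qquad\sum_p\n_p\le(k,l).
$$
Additivity and multiplicativity of the index give \eqref{sum}.
\end{proof}

\section{Analysis of the radial problem}\label{sec:rad}

In this section we compute the factors that belong to maxima and minima.

\begin{proposition}\label{radial}
Let $Q=\pm|z|^2$ and $\alpha\in\N_0^2$. For $t$ large and $\e$ small,
$E_{Q,\alpha}\equiv\Theta_\alpha$.
\end{proposition}

We need two lemmas. The first is a known fact of equivariant degree theory, see
\cite{imv,iv}; we recall its proof. Let $C_{rad}$ be the subspace of radial
functions in $C(\overline B_1)$.

\begin{lemma}\label{circle}
Let $T$ be a completely continuous map of $C(\overline B_1)$ that commutes with
rotations, and let $\F$ be an invariant isolated set of fixed points. Then
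$\ind(T,\F)=\ind(T|_{C_{rad}},\F\cap C_{rad})$.
\end{lemma}

\begin{proof}
On the closure of a small invariant neighborhood of $\F$, approximate $T$
uniformly by a map with values in the space $Y$ of polynomials of some bounded
degree. Averaging over rotations makes the approximation equivariant. By the
reduction property of the degree, we may work in $Y=Y_0\oplus Y_1$, where
$Y_0=Y\cap C_{rad}$ and $Y_1$ is its invariant complement, endowed with an
invariant norm.

Replace $T(u_0+u_1)$ by $T(u_0+\zeta(\|u_1\|)u_1)$, where $0\le\zeta\le1$
vanishes near $0$ and equals $1$ outside a small neighborhood of $0$. This is a
small equivariant perturbation, and near $Y_0$ it takes values in $Y_0$. So its
fixed points in $Y_0$ form an isolated set, whose index is that of the
restriction to $Y_0$.

The other fixed points form a compact invariant subset of $Y\setminus Y_0$. For
every large prime $\mathfrak p$, the cyclic group of rotations of order
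$\mathfrak p$ acts freely on $Y\setminus Y_0$. By transversality on the quotient,
a small perturbation commuting with this group makes these fixed points
non-degenerate. They then come in orbits of $\mathfrak p$ points of equal index.
Their total index is thus divisible by all large primes, and it vanishes.
\end{proof}

Next we study the radial equation with $t=0$. For $u\in C_{rad}$ put
$$
f_i=\e r^{2\alpha_i}e^{\kappa_iu},\qquad
Wu(r)=\int_0^r\log\frac r\xi\ \nu(f)(\xi)\,\xi\,d\xi .
$$
For $a\in\R$ let $u_a$ solve $u+Wu=a$. This is the radial solution of
$-\Delta u=\nu(f)$ with $u(0)=a$. It exists on all of $[0,1]$, because
$\mathcal E=\frac12u'^2+\sum_i\kappa_i^{-2}f_i$ satisfies
$\mathcal E'\le C\mathcal E/r$. It depends smoothly on $a$, as an element of
$C^1[0,1]$.

The second lemma shows that each nodal region changes the masses by one of the
maps $\mathsf r_i$. For $\gamma=1$ and $\alpha=0$ these solutions are radial
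versions of the bubble towers of \cite{gp}.

\begin{lemma}\label{shoot}
Fix $m_0\in\N$. For $\e$ small the following hold.
\begin{itemize}
\item[(i)] If $|a|\le1$, then $u_a=a+O(\e)$ and $\int_{B_1}|f|=O(\e)$.
\item[(ii)] If $\pm a\ge1$, the first $m_0$ zeros $r_1<r_2<\cdots$ of $u_a$ in
$(0,1]$, as far as they exist, are simple. Moreover
$\int_{B_{r_j}}f=8\pi s^{\pm j}+o(1)$ as $\e\to0$, uniformly in $a$.
\item[(iii)] For fixed $\e$ and $|a|$ large, $u_a$ has at least $m_0$ zeros in
$(0,1]$.
\end{itemize}
\end{lemma}

\begin{proof}
As long as $|u_a|\le2$ we have $Wu_a=O(\e)$. This gives (i).

For $\tau\le0$ set
$$
U(\tau)=u_a(e^\tau),\qquad w_i=\log\e+2(1+\alpha_i)\tau+\kappa_iU,\qquad
s(\tau)=\frac1{8\pi}\int_{B_{e^\tau}}f .
$$
Then
$$
s_i'=\tfrac14e^{w_i},\qquad U'=-4\nu(s),\qquad w_i'=2\beta_i(s).
$$
Put $\tau_0=-\infty$ and $\tau_j=\log r_j$. We prove (ii) by induction on $j$,
assuming $s(\tau_{j-1})=s^{\pm(j-1)}+o(1)$. On $J=(\tau_{j-1},\tau_j)$ let $i$ be
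the index with $\kappa_iU>0$, and let $i'$ be the other one. The previous zeros
are simple, so $i$ alternates with $j$ and $s^{\pm j}=\mathsf r_i(s^{\pm(j-1)})$.

On $J$ we have $e^{w_{i'}}\le\e e^{2\tau}$. Since
$w_i''+e^{w_i}=-(\kappa_i/\kappa_{i'})e^{w_{i'}}$, the function
$H=(w_i'^2+2e^{w_i})^{1/2}$ satisfies $|H'|\le2e^{w_{i'}}$. Therefore
\begin{equation}\label{H}
\osc_Js_{i'}\le\e,\qquad\osc_JH\le\e .
\end{equation}
At both ends of $J$ we have $e^{w_i}\le\e$. Hence
\begin{equation}\label{abs}
|\beta_i(s(\tau_j))|=\beta_i(s^{\pm(j-1)})+o(1).
\end{equation}

We claim that $\beta_i(s(\tau_j))<0$ for small $\e$. Let first $j\ge2$. Then
$\beta_{i'}(s^{\pm(j-1)})<0$, which implies $\beta_i(s^{\pm(j-1)})>1+\alpha_i$.
On the other hand $\kappa_iU'(\tau_j)\le0$, that is,
$\beta_i(s(\tau_j))\le1+\alpha_i$. The claim follows from \eqref{abs}.

Let now $j=1$, and suppose the claim fails along a sequence $\e\to0$. Then
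\eqref{H} and \eqref{abs} give $s(\tau_1)=o(1)$. By monotonicity $s=o(1)$ on $J$,
so $w_1',w_2'\ge1$ there. Thus $e^{w_1},e^{w_2}\le\e e^{\tau-\tau_1}$ and
$|U''|\le2\e e^{\tau-\tau_1}$ on $J$. Integrating twice we get
$|a|=|U(-\infty)-U(\tau_1)|\le2\e$, a contradiction.

We have shown that across $J$, up to $o(1)$, the coordinate $s_{i'}$ is unchanged
and $\beta_i$ changes to its opposite. This means that
$s(\tau_j)=s^{\pm j}+o(1)$. As $\beta_i(s(\tau_j))<0$, we have
$\nu(s(\tau_j))\ne0$, so the zero is simple. This proves (ii).

For (iii), fix $\e$ and suppose that $|a_n|\to\infty$ while $u_{a_n}$ has fewer
than $m_0$ zeros. Estimate \eqref{H} also holds between the last zero (or
$-\infty$) and $\tau=0$. So $s_{i'}(0)$, $w_i'(0)$ and $e^{w_i(0)}$ are bounded,
while $\kappa_iU(0)\ge0$. It follows that $\int_{B_1}|f_n|$ and $u_{a_n}(1)$ are
bounded. Now
$$
u_{a_n}=u_{a_n}(1)+N*\big(\nu(f_n)1_{B_1}\big).
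$$
Hence $f_n$ is $\alpha$-admissible, with $c_{i,n}=\e e^{\kappa_iu_{a_n}(1)}$
bounded away from zero. By Lemmas \ref{poho} and \ref{small}, a subsequence of
$a_n=u_{a_n}(0)$ is bounded, a contradiction.
\end{proof}

\begin{proof}[Proof of Proposition \ref{radial}]
Fix $\n\le(k,l)$.

\smallskip
\noindent\emph{Step 1: reduction to $t=0$.}
By Lemma \ref{circle} we may work in $C_{rad}$. Replace $tQ$ by $\theta tQ$,
$\theta\in[0,1]$. The potential of a radial density on $B_1$ vanishes on
$\partial B_1$, so a radial fixed point satisfies
$$
|u(r)|\le\frac1{2\pi}\log\frac1r\int_{B_1}|f| .
$$
For $\e$ small, the second condition in \eqref{Fn} therefore follows from the
first. Moreover the last paragraph of the proof of Lemma \ref{confine} applies,
uniformly in $\theta$. It shows that the pairs $(\theta,u)$ satisfying the first
condition form a compact set, on which that inequality is strict. We may thus
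compute $e_{Q,\alpha}(\n)$ at $\theta=0$, where the map is
$$
Tu=(Wu)(1)-Wu .
$$

\noindent\emph{Step 2: reduction to one variable.}
Let $\phi(a)=u_a(1)$. For $b\in\R$, the fixed points of $T+b$ are the functions
$u_a$ with $\phi(a)=b$. Let $W'$ be the derivative of $W$ at $u_a$, and let
$\psi=\partial_au_a=(I+W')^{-1}1$. Then
$$
\big(I-T'(u_a)\big)\varphi=(I+W')\big(\varphi-(W'\varphi)(1)\,\psi\big).
$$
The Volterra operator $W'$ has no nonzero eigenvalue, so $I+W'$ has degree $1$.
The second factor is a rank one perturbation of the identity, with determinant
$1-(W'\psi)(1)=\psi(1)=\phi'(a)$. Take for $b$ a small regular value of $\phi$.
We conclude that the index of an isolated set $\{u_a:a\in A\}$ of fixed points of
$T$ equals the Brouwer degree of $\phi$ on a small neighborhood of $A$. We denote
this degree by $\deg(\phi,A)$.

\smallskip
\noindent\emph{Step 3: counting.}
Take $m_0=k+l+2$, so that $|s^{\pm m_0}|\ge k+l+2$. Define
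$$
A_0=\{a:|a|\le1,\ \phi(a)=0\},\qquad
A_{\pm j}=\{a:\pm a\ge1,\ r_j=1\}\quad(1\le j<m_0).
$$
By Lemma \ref{shoot}, these sets are disjoint, compact and relatively open in
$\phi^{-1}(0)$. The same lemma shows that the zeros of $\phi$ for which $u_a$
satisfies \eqref{Fn} form the union of those $A_m$ with $s^m=\n$. Hence
$$
e_{Q,\alpha}(\n)=\sum_{m:\,s^m=\n}\deg(\phi,A_m),
$$
and it remains to prove that $\deg(\phi,A_m)=(-1)^m$. For $m=0$ this follows
from $\phi(-1)<0<\phi(1)$.

Let $1\le j<m_0$. For $|a|\ge1$ put $\iota(a)=1$ if $u_a$ has at least $j$ zeros
in the open interval $(0,1)$, and $\iota(a)=0$ otherwise. The first $m_0$ zeros
are simple, so $\iota$ is locally constant off $A_j\cup A_{-j}$. By
Lemma \ref{shoot}, $\iota(\pm1)=0$, and $\iota(a)=1$ for $|a|$ large.

For $a\ge1$, the function $u_a$ has sign $(-1)^j$ just after its $j$-th zero. So
near $A_j$ we have $\iota(a)=1$ if and only if $(-1)^j\phi(a)>0$. Choose a small
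neighborhood of $A_j$ consisting of finitely many intervals $(a',a'')$ with
disjoint closures. Then
$$
(-1)^j\deg(\phi,A_j)=\sum_{(a',a'')}\big(\iota(a'')-\iota(a')\big)
=\iota(+\infty)-\iota(1)=1,
$$
because the sum telescopes. Near $A_{-j}$ we have instead $\iota(a)=1$ if and
only if $(-1)^j\phi(a)<0$. The same computation gives
$(-1)^j\deg(\phi,A_{-j})=\iota(-\infty)-\iota(-1)=1$.
\end{proof}

\section{Proof of the main results}\label{sec:proof}

Only the factor of a saddle remains to be identified.

\begin{proof}[Proof of Theorem \ref{main2}]
The degree is well defined by Proposition \ref{bound}. Fix $(k,l)$ and let
$E_*=E_{z_1^2-z_2^2,\,0}$. We use three adapted Morse functions. Two of them are
on the round sphere of area one, with no singular sources and the same $\gamma$.
The first has one minimum and one maximum. The second has one minimum, one saddle
and two maxima. The third is on $M$, with $p_0$ minima, $p_1$ saddles and $p_2$
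maxima. Choose $t$ large and then $\e$ small, so that Propositions \ref{factor}
and \ref{radial} hold for all three functions.

For the two functions on the sphere, the left-hand side in
Proposition \ref{factor} is the same. Hence $\Theta_0^2\equiv\Theta_0^3E_*$. The
series $\Theta_0$ has constant term $1$, so it is invertible and
$$
E_*\equiv\Theta_0^{-1}.
$$
For the function on $M$ we now obtain
$$
(1-x)(1-y)\sum_{k',l'\ge0}d_{k',l'}\,x^{k'}y^{l'}
\equiv\Theta_0^{\,p_0-p_1+p_2-|S|}\prod_{q\in S}\Theta_{\alpha_q}.
$$
Since $p_0-p_1+p_2=\chi(M)$ and $(k,l)$ is arbitrary, the theorem follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Let $\gamma=1$ and $\alpha=0$. By induction on $j\ge1$, the $j$-th step adds
$2j-1$ to one coordinate, and
$$
\{s^j,s^{-j}\}=\Big\{\Big(\tfrac{j(j+1)}2,\tfrac{j(j-1)}2\Big),
\Big(\tfrac{j(j-1)}2,\tfrac{j(j+1)}2\Big)\Big\}.
$$
Thus $\Theta_0=\Theta$, and we apply Theorem \ref{main2} with $S=\emptyset$.
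\end{proof}

\begin{proof}[Proof of Corollary \ref{sphere}]
Write $\Theta^2$ as a sum over $(m,m')\in\Z^2$, and put $a=m+m'$, $b=m-m'$.
Theorem \ref{main} shows that $d_{k,l}=\sum(-1)^a$, where the sum runs over the
pairs $(a,b)\in\Z^2$ with $a+b$ even and
\begin{equation}\label{discs}
(a+1)^2+b^2\le4k+1,\qquad(a-1)^2+b^2\le4l+1 .
\end{equation}

(i) The terms with $b\neq0$ come in equal pairs. So $d_{k,l}$ has the parity of
the number of $m\in\Z$ with $m(m+1)\le k$ and $m(m-1)\le l$. Let $j$ and $j'$ be
the largest integers with $j(j+1)\le k$ and $j'(j'+1)\le l$. We are counting the
integers in $[-j-1,j]\cap[-j',j'+1]$. There are $2j+1$ of them if $j=j'$, and
$2\min\{j,j'\}+2$ otherwise.

For the other two parts let
$\mathcal L=\{(c,b)\in\Z^2:c+b\text{ odd},\ c^2+b^2\le4k+1\}$. Exchanging $c$ and
$b$ shows that
\begin{equation}\label{zero}
\sum_{(c,b)\in\mathcal L}(-1)^{c+1}=0 .
\end{equation}

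(ii) For $k=l$, condition \eqref{discs} reads $(|a|+1)^2+b^2\le4k+1$. Put $c=a+1$
if $a\ge0$, and $c=a-1$ if $a<0$. This identifies our pairs with the points of
$\mathcal L$ outside the columns $c=0$ and $c=-1$. Each $b$ with $b^2\le4k+1$
occurs in exactly one of these columns, with sign $(-1)^{c+1}=(-1)^b$. By
\eqref{zero},
$$
d_{k,k}=-\sum_{b^2\le4k+1}(-1)^b=(-1)^{1+\lfloor\sqrt{4k+1}\rfloor}.
$$

(iii) By symmetry we may assume $\sqrt{4l+1}\ge\sqrt{4k+1}+2$. The first
inequality in \eqref{discs} then implies the second, and \eqref{zero} with
$c=a+1$ gives $d_{k,l}=0$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{genus}]
The matrix $(2\kappa_i/\kappa_j)_{i,j}$ is a symmetrizable generalized Cartan
matrix. Let $\eta_1,\eta_2$ be the simple roots of its Kac--Moody algebra, and
put $x=e^{-\eta_1}$, $y=e^{-\eta_2}$. Let $\varpi$ and $\varrho$ be weights that
take the values $\alpha_i$ and $1$, respectively, on the $i$-th simple coroot.
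Then $\beta_i(s)$ is the value of $\varpi+\varrho-s_1\eta_1-s_2\eta_2$ on that
coroot, so $\mathsf r_i$ describes the $i$-th simple reflection. The Weyl group
$\mathcal W$ is infinite dihedral. Hence
$$
\Theta_\alpha=\sum_{w\in\mathcal W}\det(w)\,e^{w(\varpi+\varrho)-(\varpi+\varrho)} .
$$
The Weyl--Kac formulas \cite[\S10.4]{k} state that
$$
\Theta_0=\prod_{\eta>0}(1-e^{-\eta})^{\operatorname{mult}\eta},\qquad
\frac{\Theta_\alpha}{\Theta_0}=e^{-\varpi}\operatorname{ch}L(\varpi),
$$
where the product runs over the positive roots and $L(\varpi)$ is the irreducible
module of highest weight $\varpi$. Thus $\Theta_0^{-1}$ and
$\Theta_\alpha/\Theta_0$ have nonnegative coefficients and constant term $1$. If
$\chi\le0$, the same is true of $\Theta_0^\chi\prod_q(\Theta_{\alpha_q}/\Theta_0)$.
By Theorem \ref{main2}, $d_{k,l}$ is the sum of the coefficients of this series
with exponents at most $(k,l)$. Therefore $d_{k,l}\ge1$.
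\end{proof}

\end{document}
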